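\documentclass[12pt,a4paper]{amsart}
\usepackage{a4,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{rost}{Rost Nilpotence Principle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\sF}{\mathcal F}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\HL}{H_{\rm L}}

\begin{document}

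\title{\'Etale motivic descent and the range of Rost nilpotence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Rost nilpotence principle predicts that a self-correspondence of a smooth projective scheme is nilpotent as soon as it dies over some field extension. Rosenschon and Sawant established an \'etale motivic version for Galois extensions of perfect fields, with the characteristic inverted. We prove this version integrally, for every extension of every field, and deduce the principle itself for all surfaces. We then show that dimension $2$ is the limit: over any field with a discrete valuation, there is a geometrically rational threefold whose Chow motive has a nonzero summand that vanishes over a quadratic extension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective scheme over a field $k$, and write $\End_k(X)$ for the endomorphism ring of its integral Chow motive $h(X)$. The correspondences that become zero over some extension of $k$ form an ideal $I(X)\subset\End_k(X)$. The \emph{Rost nilpotence principle} for $X$ asserts that all elements of $I(X)$ are nilpotent. It goes back to Rost's work on quadrics \cite{Rost}, and was extended to projective homogeneous varieties by Chernousov, Gille and Merkurjev \cite{CGM}. Gille obtained it for geometrically rational surfaces, for geometrically integral surfaces in characteristic $0$, and for threefolds birational to toric models in characteristic $0$ \cite{Gille1,Gille2,Gille3}.

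Rosenschon and Sawant \cite{RS} approached the problem through the \'etale motivic, or Lichtenbaum, cohomology groups $\HL^m(-,\Z(n))$. Their main theorem states that if $k$ is perfect of exponential characteristic $p$ and $\alpha\in\End_k(X)$ dies over a Galois extension, then $\alpha$ acts nilpotently on $\HL^m(X\times X,\Z(n))[1/p]$. Diaz \cite{Diaz} treated $p$-torsion over perfect fields by means of logarithmic Hodge--Witt cohomology. Over such fields he proved the principle for surfaces, and for threefolds whose zero-cycles are universally supported on a surface. Kok and Zhou \cite{KZ} gave a criterion in terms of refined unramified cohomology. Recently Kumallagov \cite{Kum} obtained uniform bounds, among them $I(X)^5=0$ for integral surfaces in characteristic $0$. These works leave open the case of general surfaces over imperfect fields and the case of general threefolds.

We first remove the three restrictions from the theorem of Rosenschon and Sawant. The field and the extension may be arbitrary, and no prime has to be inverted.

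\begin{theorem}\label{thm etale}
Let $X$ be a smooth projective scheme and $T$ a smooth quasi-projective scheme over an arbitrary field $k$. For all $m,n\geq0$, the ideal $I(X)^{m+1}$ annihilates $\HL^m(X\times T,\Z(n))$. For $m<0$, this group is annihilated by $I(X)$.
\end{theorem}

We then determine the dimensions in which the same conclusion holds for Chow groups.

\begin{theorem}\label{thm surfaces}
If $X$ is a smooth projective scheme of dimension $d\leq2$ over an arbitrary field, then $I(X)^{2d+1}=0$.
\end{theorem}

\begin{theorem}\label{thm threefolds}
Let $E/k$ be a separable quadratic extension such that some discrete valuation of $k$ has a unique extension to $E$. Then there is a smooth projective threefold $X$ over $k$, rational over $E$, with
\[
h(X)\simeq M_0\oplus M,\qquad M\neq0,\qquad M_E=0,
\]
where $M_0$ is a sum of Tate twists of $h(\Spec k)$ and $h(\Spec E)$. In particular, $I(X)$ contains a nonzero idempotent.
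\end{theorem}

If $k$ has a discrete valuation with uniformizer $\varpi$, the polynomial $s^2+\varpi s+\varpi$ defines such an extension $E$. Taking products with projective spaces, we conclude that \emph{over any field with a discrete valuation, the Rost nilpotence principle holds for all smooth projective schemes of dimension $d$ if and only if $d\leq2$.} This covers all global fields, all nonarchimedean local fields and all function fields of positive dimension. Over $\Q$, one can take for $X$ a smooth projective model of
\begin{equation}\label{eq example}
y^2+yz+z^2=x(1-x)\left(x-\frac{(2s+13)(s^2+4s+16)}{63\,(s^2+2s+4)}\right).
\end{equation}

For torsion prime to $p$, and for perfect fields, the proof of Theorem \ref{thm etale} is the Hochschild--Serre argument of \cite{RS}, combined with a Bockstein argument as in \cite{Diaz}. Inseparable extensions require a different method, and we use descent for the syntomic cohomology of Bhatt, Morrow and Scholze \cite{BMS}.

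The proof of Theorem \ref{thm threefolds} is elementary and independent of Theorem \ref{thm etale}. The threefold is a pencil of Ch\^atelet surfaces. We detect $M$ by evaluating a ramified quaternion class on zero-cycles, as in the Brauer--Manin pairing, but we count only the points lying over one residue disc of the base of the pencil. For earlier examples of zero-cycles over local fields that escape cohomological invariants, see Parimala--Suresh \cite{PS} and Esnault--Wittenberg \cite{EW}.

\subsection*{Notation}
Smooth schemes are assumed to be quasi-projective and equidimensional. A subscript denotes extension of scalars, and $k_s\subset\bar k$ are separable and algebraic closures of $k$. Discrete valuations are nontrivial and of rank one. Tate cohomology of a finite group is denoted by $\hat H^i$.

\section{Correspondences and extension of scalars}

We use covariant Chow motives with integral coefficients. Thus, for smooth projective $X$ and $Y$,
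\[
\Hom(h(X)(a),h(Y)(b))=\CH_{\dim X+a-b}(X\times Y),
\]
with the usual composition of correspondences \cite[Chapter 16]{Fulton}. We put $\mathbf 1=h(\Spec k)$, so that $\CH_0(X)=\Hom(\mathbf 1,h(X))$. Let $I(X)$ be the set of all $\alpha\in\End_k(X)$ such that $\alpha_E=0$ for some field extension $E/k$.

\begin{lemma}\label{lem finite}
Any finite subset of $I(X)$ vanishes over a finite extension $E/k$, and is then killed by $[E:k]$. In particular, $I(X)$ is a two-sided ideal.
\end{lemma}

\begin{proof}
Suppose $\alpha_F=0$. After enlarging $F$ we have $\bar k\subset F$, so $F$ is a filtered union of smooth $\bar k$-algebras. The class $\alpha$ vanishes over one of these algebras, and restriction to a closed point gives $\alpha_{\bar k}=0$. Finitely many rational equivalences over $\bar k$ are defined over a finite extension $E$. Restriction to $E$ followed by push-forward is multiplication by $[E:k]$.
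\end{proof}

The statement under study is the following.

\begin{rost}
Every $\alpha\in I(X)$ satisfies $\alpha^{\circ N}=0$ for some $N\geq1$.
\end{rost}

\section{\'Etale motivic cohomology and descent}

For a smooth scheme $Y$ over a field, an abelian group $A$ and $n\geq0$, let $A(n)=z^n(-,\bullet)\otimes A[-2n]$ be Bloch's cycle complex. Its Zariski hypercohomology is motivic cohomology, and its \'etale hypercohomology is $\HL^*(Y,A(n))$. We use the following standard facts.

\begin{enumerate}[label=(L\arabic*)]
\item Motivic and Lichtenbaum cohomology agree for $A=\Q$ \cite[Th\'eor\`eme 2.6]{Kahn}.
\item In the \'etale topology, $\Z/e(n)\simeq\mu_e^{\otimes n}$ if $e$ is invertible on $Y$. In characteristic $p$, the map $d\log$ gives $\Z/p^r(n)\simeq\nu_r(n)[-n]$, where $\nu_r(n)=W_r\Omega^n_{\log}$ \cite{GL1,GL2}.
\item There are products and pull-backs. For a finite morphism $g\colon Y'\to Y$ of smooth schemes, with $c=\dim Y-\dim Y'$, push-forward of cycles gives $g_*A(n)\to A(n+c)[2c]$. As $g_*$ is exact on \'etale sheaves, this induces a push-forward on $\HL^*$. It is functorial, satisfies the projection formula, and commutes with smooth base change and with extension of the ground field. These properties are inherited from the cycle complexes \cite{Bloch1,Bloch2}.
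\item For $n\geq a$, the powers of the hyperplane class give an isomorphism
\[
\bigoplus_{i=0}^a\HL^{m-2i}(Y,A(n-i))\simeq\HL^m(\P^a\times Y,A(n)).
\]
Indeed, (L1) and (L2) reduce this to the projective bundle formulas for higher Chow groups, for $\mu_e^{\otimes n}$, and for $\nu_r(n)$ \cite[Chapitre I]{Gros}.
\end{enumerate}

The cited results on $\nu_r(n)$ are usually stated over perfect fields. They extend to all fields of characteristic $p$, because $Y$ is a limit of smooth $\F_p$-schemes with flat affine transition maps.

The action of correspondences is constructed in \cite{RS} only after inverting $p$, so we first define it integrally, by the usual method for oriented cohomology theories. Let $A$ be $\Z$ or $\Z/e$. Let $X$ be smooth and projective of dimension $d$, and let $T$ be smooth. For a product $\Pi$ of projective spaces, let $\int_\Pi$ extract the coefficient of the top monomial in the hyperplane classes, using (L4). Choose a finite morphism $g\colon X\to\Pi$ and put
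\[
\textstyle\int_X=\int_\Pi\circ\,(g\times1)_*\colon\ \HL^{m+2d}(X\times T,A(n+d))\to\HL^m(T,A(n)).
\]
For $\alpha\in\End_k(X)$ and $\beta\in\HL^m(X\times T,A(n))$, set
\begin{equation}\label{eq action}
\textstyle\alpha_*\beta=\int_X p_{12}^*\alpha\cdot p_{13}^*\beta,
\end{equation}
where we integrate over the first factor of $X\times X\times T$.

\begin{lemma}\label{lem action}
The map $\int_X$ is independent of $g$. Formula \eqref{eq action} makes $\HL^m(X\times T,A(n))$ an $\End_k(X)$-module. The Bockstein maps and the comparison maps from motivic cohomology are $\End_k(X)$-linear.
\end{lemma}

\begin{proof}
We omit $T$ from the notation. By (L3) and (L4), $\int_\Pi$ is linear over the cohomology of the remaining factors, and it commutes with finite push-forward and smooth pull-back in those factors.

Let $g'\colon X\to\Pi'$ be another choice, with graph $\gamma\colon X\to X\times\Pi'$. The projection formula gives $\gamma_*\beta=[\gamma(X)]\cdot p_X^*\beta$, so $\int_{\Pi'}\gamma_*\beta=\beta$. Since $(g,g')=(g\times1)\circ\gamma$, we obtain $\int_{\Pi\times\Pi'}(g,g')_*=\int_\Pi g_*$. Independence follows by symmetry.

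Consequently $\int_X$ has the same linearity and base change properties as $\int_\Pi$, and $\int_{X\times X'}=\int_X\int_{X'}$. It is compatible with the push-forward on motivic cohomology, which is given by the same recipe. The computation of \cite[Proposition 16.1.1]{Fulton} now shows that \eqref{eq action} is an action. All operations used are compatible with the coefficient sequence $0\to\Z\to\Z\to\Z/e\to0$, which gives the assertion on Bockstein maps.
\end{proof}

When $g$ is a closed immersion, this is the usual construction of the Gysin map. Hence, for $T=X$ and with $p$ inverted, \eqref{eq action} is the action considered in \cite{RS}, up to transposing $\alpha$.

In characteristic $p>0$ we shall need to extend the cohomology of $\nu_r(n)$ to nonreduced rings. Here we work in the derived $\infty$-category of abelian groups. Syntomic cohomology $\sS=\Z_p(n)^{\rm syn}/p^r$ is a functor on $\F_p$-algebras with the following properties; see \cite[\S\S7.4, 8]{BMS}, \cite[Theorem 5.1]{AMMN}, and the summary in \cite[\S4.2]{EM}.

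\begin{enumerate}[label=(S\arabic*)]
\item For regular noetherian $B$, there is a natural equivalence $\sS(B)\simeq R\Gamma_{\et}(\Spec B,\nu_r(n))[-n]$.
\item The functor $\sS$ is left Kan extended from finitely generated polynomial $\F_p$-algebras. Thus it extends to a functor on animated $\F_p$-algebras that commutes with sifted colimits.
\item On quasisyntomic $\F_p$-algebras, in particular on noetherian local complete intersections, $\sS$ has no cohomology in negative degrees and satisfies descent for faithfully flat syntomic maps.
\end{enumerate}

\begin{proposition}\label{prop finite}
For every $e\geq1$ and $i\geq0$, the ideal $I(X)^{i+1}$ annihilates $\HL^i(X\times T,\Z/e(n))$.
\end{proposition}

Put $Y=X\times T$. We may assume that $e$ is a prime power. Fix $i+1$ elements of $I(X)$ and a finite extension $E/k$ over which they all vanish. Let $\alpha$ denote any one of them.

\begin{proof}[Proof when $e$ is invertible in $k$ or $k$ is perfect]
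By (L2), the Hochschild--Serre spectral sequence
\[
H^a\bigl(\Gal(k_s/k),\HL^b(Y_{k_s},\Z/e(n))\bigr)\Rightarrow\HL^{a+b}(Y,\Z/e(n))
\]
lies in the first quadrant. The operations in \eqref{eq action} are defined on derived direct images to $(\Spec k)_{\et}$, so $\alpha$ acts on the spectral sequence. In both cases under consideration, $Y_{k_s}$ and $Y_{\bar k}$ have the same cohomology with coefficients in $\Z/e(n)$. Hence $\alpha$ acts by zero on the $E_2$-page. The filtration on $\HL^i$ has at most $i+1$ nonzero graded pieces, and the claim follows.
\end{proof}

\begin{proof}[Proof when $k$ is imperfect of characteristic $p$ and $e=p^r$]
Choose a finite affine open cover $\{U_j\}$ of $Y$. For a $k$-algebra $R$, let
\[
\sF(R)=\lim_{J\neq\emptyset}\ \sS\bigl(\sO(U_J)\otimes_kR\bigr),\qquad U_J=\bigcap_{j\in J}U_j.
\]
This limit is finite, so $\sF$ commutes with sifted colimits by (S2). Therefore $\sF$ is left Kan extended from finitely generated polynomial $k$-algebras. Likewise, as a functor on $E$-algebras, it is left Kan extended from finitely generated polynomial $E$-algebras.

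Let $\mathcal C$ be the full subcategory of $k$-algebras whose objects are the finitely generated polynomial algebras over $k$ and over $E$. By transitivity of Kan extensions, $\sF$ is also left Kan extended from $\mathcal C$. For $R\in\mathcal C$, the scheme $Y_R$ is smooth over $k$ or over $E$, and $\sF(R)=R\Gamma_{\et}(Y_R,\nu_r(n))[-n]$ by (S1).

We claim that \eqref{eq action} defines an endomorphism of the functor $\sF|_{\mathcal C}$. As $k$ is infinite, a general linear projection gives a finite, generically \'etale morphism $g\colon X\to\P^d$, which we use to compute $\int_X$. Fix a cocycle representing the class of $\alpha$ in $H^d_{\et}(X\times X,\nu_r(d))$. Pull-back, cup product with this cocycle, and the projective bundle equivalence are natural in $R$, since $\nu_r(*)$ is a presheaf of graded rings.

It remains to consider the push-forward along $g$. By (L2), it is induced by a map of sheaves
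\[
(g\times1)_*\nu_r(n+d)\to\nu_r(n+d)
\]
on $(\P^d\times Y)_R$. Let $V\subset\P^d$ be a dense open set over which $g$ is \'etale. Over $V$ this map is the sum over the sheets of $g$, which commutes with all morphisms in $\mathcal C$. A section of $\nu_r(n+d)$ on a scheme smooth over a field is determined by its restriction to a dense open set \cite[Corollaire 1.6]{GrosSuwa}. The inverse image of $V$ is dense for every $R\in\mathcal C$, so the claim follows.

By the universal property of left Kan extension, $\alpha$ now defines an endomorphism of $\sF$. Our cocycle becomes a coboundary over $E$. Hence this endomorphism is null-homotopic on the category of finitely generated polynomial $E$-algebras and $E$-algebra maps. Applying the universal property over $E$, we find that it is null-homotopic on all $E$-algebras. In particular, $\alpha$ acts by zero on $H^*(\sF(R))$ whenever the $k$-algebra $R$ admits a $k$-algebra map from $E$.

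The map $k\to E$ is faithfully flat and syntomic. By (S3), there is a first quadrant spectral sequence
\[
E_1^{a,b}=H^b\bigl(\sF(E^{\otimes_k(a+1)})\bigr)\Rightarrow H^{a+b}(\sF(k))=\HL^{a+b}(Y,\Z/p^r(n)).
\]
The correspondence $\alpha$ acts on it, and acts by zero on the $E_1$-page. We conclude as in the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm etale}]
Let $\beta\in\HL^m(X\times T,\Z(n))$ and $\alpha\in I(X)$. By Lemma \ref{lem finite}, the class $\alpha_*\beta$ is killed by some $e\geq1$. It is therefore the Bockstein of a class in $\HL^{m-1}(X\times T,\Z/e(n))$. For $m\leq0$ this group is zero by (L2). For $m\geq1$ it is annihilated by $I(X)^m$, by Proposition \ref{prop finite}.
\end{proof}

\section{Rost nilpotence for surfaces and threefolds}

We begin with the positive result.

\begin{proof}[Proof of Theorem \ref{thm surfaces}]
For $d\leq2$ and $Y$ smooth over any field, the comparison map $\CH^d(Y)\to\HL^{2d}(Y,\Z(d))$ is injective. This is clear for $d=0$, follows from $\Z(1)\simeq\mathbb G_m[-1]$ for $d=1$, and is \cite[Proposition 2.9]{Kahn} for $d=2$. Take $Y=X\times X$. By Lemma \ref{lem action} and Theorem \ref{thm etale}, the ideal $I(X)^{2d+1}$ annihilates $\End_k(X)$. Applying this to the diagonal gives the result.
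\end{proof}

The rest of the section proves Theorem \ref{thm threefolds}. Let $E/k$ be as in that theorem, with Galois group $G=\{1,\sigma\}$ and norm form $N$. There is no restriction on the characteristic. For a field $F\supset k$, we call an element of $F^*$ a \emph{norm} if it lies in $N((E\otimes_kF)^*)$. Squares are norms. If $E$ embeds in $F$ over $k$, then every element of $F^*$ is a norm.

\subsection*{Construction of the threefold}

\begin{lemma}\label{lem K}
There is a complete discretely valued field $K\supset k$, whose valuation is nontrivial on $k$, such that $L=E\otimes_kK$ is an unramified field extension of $K$.
\end{lemma}

\begin{proof}
Let $K_0$ be the completion of $k(\xi)$ for the Gauss extension of the given valuation. Every extension of this valuation to $E(\xi)$ is the Gauss extension of its restriction to $E$. So there is only one, and $E_0=E\otimes_kK_0$ is a field. The equation $\eta^2-\eta=\xi$ defines an unramified quadratic extension $U/K_0$. If $E_0\simeq U$, take $K=K_0$. Otherwise $E_0U/K_0$ is biquadratic, and we take for $K$ its third quadratic subfield. Then $L=E_0U=UK$ is unramified over $K$.
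\end{proof}

Fix such a field $K$. Let $v$ be its normalized valuation, $O$ its valuation ring, $\varpi$ a uniformizer, and $|\cdot|$ the absolute value on $\bar K$. Let $\kappa\subset\kappa'$ be the residue fields of $K\subset L$.

Choose $\theta\in E$ such that $\theta,\sigma\theta$ form a basis of $E/k$. For $c\in k^*$, put $q_c(s)=(s-c\theta)(s-c\,\sigma\theta)\in k[s]$. For $t\in k$ with $0<|t|<1$, define $l(s)=c_1s+c_0\in k[s]$ by the condition
\[
l(\theta)=\frac{q_t(\theta)}{q_{t^2}(\theta)}=\frac{\theta-t\,\sigma\theta}{(1+t)(\theta-t^2\sigma\theta)}.
\]
The right-hand side is not in $k$, because $t\neq t^2$. Hence $c_1\neq0$. As $t\to0$, the right-hand side tends to $1$ in $L=K\oplus K\theta$. We may therefore fix $t$ so that
\[
|t\theta|<1,\qquad|c_0-1|<1,\qquad|c_1|<1.
\]
Set
\[
\lambda=l\,q_{t^2}/q_t\in k(s),\qquad f=x(1-x)(x-\lambda)\in k(s,x).
\]
The cubic polynomial $l\,q_{t^2}-q_t$ vanishes at $\theta$, so it is $q_1$ times a linear polynomial. The polynomials $q_1,q_t,q_{t^2}$ are irreducible and distinct. Modulo $\varpi$ we have $q_t\equiv q_{t^2}\equiv s^2$ and $l\equiv1$. This gives the following properties.

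\begin{enumerate}[label=(\alph*)]
\item The map $\lambda\colon\P^1\to\P^1$ has degree $3$ and $\lambda(\infty)=\infty$. Each of its fibres over $0,1,\infty$ is isomorphic to $\Spec k\sqcup\Spec E$.
\item For the Gauss valuation of $K(s)$, the function $\lambda$ is a unit with residue $1$.
\item Let $s_0\in\bar K$ satisfy $|s_0|<1$, and suppose that $E$ does not embed in $K(s_0)$ over $k$. Then $l(s_0)$ is a unit, and $q_t(s_0)$ and $q_{t^2}(s_0)$ are nonzero and are norms.
\item $\lambda(0)=c_0t^2$.
\end{enumerate}

On $\P^1_s\times\P^1_x$, the divisor of $q_tf$ is
\[
\{x=0\}+\{x=1\}+\Gamma-3\{x=\infty\}-3\{s=\infty\},
\]
where $\Gamma$ is the graph of $\lambda$. Let $B$ be its support. By (a), the singular points of $B$ are as follows.
\begin{itemize}
\item There are four rational nodes, one for each pair consisting of a curve among $\Gamma$, $\{s=\infty\}$ and a curve among $\{x=0\}$, $\{x=1\}$.
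\item There are three nodes with residue field $E$, at which $\Gamma$ meets $\{x=0\}$, $\{x=1\}$ and $\{x=\infty\}$.
\item There is an ordinary triple point $(\infty,\infty)$, which lies on $\Gamma$, $\{s=\infty\}$ and $\{x=\infty\}$.
\end{itemize}
Blow up the triple point. The function $q_tf$ has order $-5$ along the exceptional curve. The reduced total transform of $B$ has six components, which meet in seven rational nodes and three nodes with residue field $E$. Blow up these ten points, and call the resulting surface $S$. Along the ten new exceptional curves, $q_tf$ has even order. Hence
\[
\operatorname{div}_S(q_tf)=C_1+\dots+C_6-2D,
\]
where the $C_i\simeq\P^1_k$ are disjoint and $D$ is a divisor supported over $B$. Thus $q_tf$ defines a section $b$ of $\sO_S(2D)$ with smooth zero scheme $C=\bigsqcup C_i$.

Let $X$ be the conic bundle
\[
N(y)=bz^2
\]
in the projective bundle of lines in $(E\otimes_k\sO_S(D))\oplus\sO_S$. Over $E$ its equation is $y_1y_2=bz^2$, and $\sigma$ exchanges $y_1$ and $y_2$. The map $(y_1:z)=(bz:y_2)$ identifies $X_E$ with the blow-up of a $\P^1$-bundle over $S_E$ along the curve $\{y_1=b=0\}\simeq C_E$. So $X$ is a smooth projective threefold and $X_E$ is rational. By the projective bundle and blow-up formulas, $h(X_E)$ is a direct sum of Tate motives.

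The locus $y=0$ in $X$ consists of six curves $\widetilde C_i$, and $\widetilde C_i$ maps isomorphically onto $C_i$. In particular, $X$ has a rational point.

\subsection*{The motive of the threefold}

\begin{lemma}\label{lem lattice}
The $G$-module $\Lambda=\Pic(X_E)$ is isomorphic to $\Z^5\oplus\Z[G]^9$. Every $G$-invariant class in $\CH^1(X_E)$ or $\CH^2(X_E)$ comes from $X$.
\end{lemma}

\begin{proof}
The surface $S$ is obtained from $\P^1\times\P^1$ by blowing up eight rational points and three points with residue field $E$. Thus $\Pic(S_E)=\Z^{10}\oplus\Z[G]^3$, an orthogonal sum of unimodular lattices. So $V=\hat H^0(G,\Pic(S_E))$ has dimension $10$ over $\F_2$, is spanned by $\Pic(S)$, and carries a nondegenerate intersection form.

Let $W\subset V$ be the span of the $C_i$. It is totally isotropic, since the $C_i$ are disjoint and $C_i^2=2\,C_i\cdot D$. Each of the seven exceptional curves over the rational nodes meets exactly two of the $C_i$, each with multiplicity one. From the list of singular points, the resulting graph on six vertices is connected. Intersecting with these seven curves, we see that $\sum C_i=0$ is the only nontrivial relation among the $C_i$ in $V$. Hence $\dim W=5$ and $W=W^\perp$.

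Let $\Sigma=\{y_2=z=0\}\subset X_E$, and let $F_i$ be the divisor $\{y_1=0\}$ over $C_i$. The description of $X_E$ as a blow-up gives
\[
\Lambda=\Pic(S_E)\oplus\Z\Sigma\oplus\bigoplus_{i=1}^6\Z F_i.
\]
In $\Lambda$ we have
\[
F_i+\sigma F_i=C_i,\qquad\sigma\Sigma-\Sigma+\sum_iF_i=D,
\]
the second relation being the divisor of the rational section $y_1/z$ of $\sO(D)$. Therefore $\Lambda'=\Lambda/\Pic(S_E)$ has the basis $\Sigma,\sigma\Sigma,F_1,\dots,F_5$, with $\sigma F_i=-F_i$. It follows that $\hat H^0(G,\Lambda')=0$, and that $F_1,\dots,F_5$ form an $\F_2$-basis of $\hat H^{-1}(G,\Lambda')$. Since $\hat H^{-1}(G,\Pic(S_E))=0$, we obtain an exact sequence
\[
0\to\hat H^{-1}(G,\Lambda)\to\F_2^5\xrightarrow{\ F_i\mapsto C_i\ }V\to\hat H^0(G,\Lambda)\to0.
\]
So $\hat H^{-1}(G,\Lambda)=0$ and $\hat H^0(G,\Lambda)=V/W$. Every $G$-lattice is a sum of trivial, sign and regular representations, and $\Lambda$ has rank $23$. This proves the first assertion.

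Classes of the form $a+\sigma a$ come from $X$, by push-forward along $X_E\to X$. It is therefore enough to show that classes from $X$ span $\hat H^0$. For $\Lambda$, the image of $\Pic(S)$ does so. Since $h(X_E)$ is a sum of Tate motives, the intersection pairing identifies $\CH^2(X_E)$ with the dual lattice $\Lambda^\vee$. Thus
\[
\hat H^0(G,\CH^2(X_E))=\Hom(V/W,\F_2)=W^\perp=W.
\]
By the projection formula, the class of $\widetilde C_i$ corresponds to $C_i\in W$. These classes span $W$.
\end{proof}

\begin{proposition}\label{prop motive}
There is a decomposition $h(X)\simeq M_0\oplus M$ with $M_E=0$, where
\[
M_0=\mathbf 1\oplus\mathbf 1(3)\oplus\bigoplus_{a=1}^2\bigl(\mathbf 1^{\oplus5}\oplus h(\Spec E)^{\oplus9}\bigr)(a).
\]
\end{proposition}

\begin{proof}
Choose a basis of $\CH^1(X_E)$ consisting of five invariant classes and nine conjugate pairs, and take the dual basis of $\CH^2(X_E)$. Together with $[X]$ and a rational point, they form a basis of $\CH^*(X_E)$ that is permuted by $G$. By Lemma \ref{lem lattice}, its invariant members lift to $X$.

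Now $\Hom(h(\Spec E)(a),h(X))=\CH_a(X_E)$. So these lifts, together with one member of each conjugate pair, define a morphism $\iota\colon M_0\to h(X)$. The dual basis defines in the same way a morphism $\pi\colon h(X)\to M_0$. As $h(X_E)$ is a sum of Tate motives, $\iota_E$ and $\pi_E$ are mutually inverse.

The map $\End(M_0)\to\End((M_0)_E)$ is injective. Indeed, there are no morphisms between summands with different twists, and the remaining morphism groups are groups $\CH^0$ of finite \'etale schemes. Hence $\pi\iota=\mathrm{id}$. So $\rho=\mathrm{id}-\iota\pi$ is an idempotent with $\rho_E=0$, and we let $M$ be its image.
\end{proof}

\subsection*{An invariant of zero-cycles}

For a finite extension $F/K$, let $\epsilon\colon F^*\to\Z/2$ be the reduction of $v\circ N_{F/K}$. It vanishes on units. It also vanishes on norms, by transitivity of the norm and because $L/K$ is unramified.

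Let $P$ be a closed point of $X_K$, or of a curve over $K$ mapping to $X_K$. The morphism $X\to\P^1\times\P^1$ gives values $s(P),x(P)\in K(P)\cup\{\infty\}$. Call $P$ \emph{small} if $s(P)\neq\infty$ and $|s(P)|<1$. Define
\[
\phi(P)=
\begin{cases}
\epsilon(x(P))&\text{if $P$ is small and $x(P)\neq0,\infty$},\\
0&\text{otherwise},
\end{cases}
\]
where $\epsilon$ is taken on $K(P)^*$. Extend $\phi$ linearly to zero-cycles. It is compatible with push-forward.

\begin{proposition}\label{prop phi}
The map $\phi$ induces a homomorphism $\CH_0(X_K)\to\Z/2$.
\end{proposition}

\begin{proof}
Let $Z$ be a normal integral projective curve over $K$ with a morphism to $X_K$. Put $F=K(Z)$ and let $g\in F^*$. We must show that $\phi(\operatorname{div}g)=0$.

We may assume that $\phi$ is nonzero at some point of $Z$. The field $E$ does not embed in the residue field of that point. By (c), it follows that $s$ defines an element of $F$, and that $x$, $q_t$ and $\lambda$ define elements of $F^*$. If $x\neq1,\lambda$ in $F$, then the generic point of $Z$ lies over the complement of $B$, and the conic $N(y)=q_tfz^2$ has an $F$-point. Since $q_t$ is a norm, we obtain:
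\begin{equation}\label{eq norm}
\text{if $x\neq1,\lambda$, then $f\in F^*$ is a norm.}
\end{equation}

For a discrete valuation $w$, we use the tame symbol
\[
\partial_w\{a,a'\}=(-1)^{w(a)w(a')}\,\overline{a^{w(a')}/a'^{\,w(a)}}.
\]
We refer to \cite[Chapter 7]{GS} for Weil reciprocity and for the compatibility of tame symbols with norm maps on $K_2$. The latter applies because all valuation rings below are excellent.

Suppose that $E\otimes_kF$ is unramified at $w$ and that $n\in F^*$ is a norm. Then
\begin{equation}\label{eq tame}
\partial_w\{n,g\}\text{ is a norm from the residue algebra of }E\otimes_kF\text{ at }w.
\end{equation}
This is trivial if $w$ splits. Otherwise $n=a^2N(y)$ with $a\in F^*$ and $y$ a unit, and then $\partial_w\{n,g\}=(\partial_w\{a,g\})^2N(\bar y)^{w(g)}$.

\smallskip
\emph{Step 1. For every small point $P\in Z$, we have $\epsilon(\partial_P\{x,g\})=\ord_P(g)\,\phi(P)$.}

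This is clear if $x$ is invertible at $P$. If $E$ embeds in $K(P)$, both sides vanish. In the remaining case, (c) shows that $\lambda$ is invertible at $P$ and $\epsilon(\lambda(P))=0$, while $x$ has a zero or a pole at $P$. In particular $x\neq1,\lambda$, so \eqref{eq norm} applies.

Write $x=nu$, with $n=f$ in the case of a zero and $n=f/x^2$ in the case of a pole. Then $n$ is a norm, and $u$ is invertible at $P$, with $u(P)=-\lambda(P)^{-1}$ or $u(P)=-1$ respectively. By \eqref{eq tame}, the left-hand side equals $\ord_P(g)\,\epsilon(u(P))=0$. Also $\phi(P)=0$ by definition.

\smallskip
\emph{Step 2. Reduction to the Gauss valuation.}

By Step 1,
\[
\phi(\operatorname{div}g)=\sum_{P\text{ small}}\epsilon(\partial_P\{x,g\}).
\]
If $s\in F$ is algebraic over $K$, then all closed points of $Z$ are small, and the sum vanishes by Weil reciprocity. Otherwise $F/K(s)$ is finite, and we put $\zeta=N_{F/K(s)}\{x,g\}\in K_2(K(s))$. The sum is then $\sum_Q\epsilon(\partial_Q\zeta)$, taken over the closed points $Q\in\mathbb A^1_K$ with $|s(Q)|<1$.

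Consider the regular local ring $R=O[s]_{(\varpi,s)}$. We have the reciprocity law (compare \cite{Kato})
\begin{equation}\label{eq reciprocity}
\sum_{\operatorname{ht}\mathfrak p=1}\ord_{R/\mathfrak p}(\partial_{\mathfrak p}\zeta)=0.
\end{equation}
Indeed, $R$ is factorial, so it suffices to check this on symbols $\{a,a'\}$ whose entries are units or prime elements. As $\{a,a\}=\{a,-1\}$, the only nontrivial case is that of two non-associate primes. There the two terms are $\pm\operatorname{length}R/(a,a')$, and they cancel.

Since $K$ is complete, the primes of height one in $R$ are $(\varpi)$ and the primes defined by the points $Q$ above. In the latter case $R/\mathfrak p=O[s(Q)]$ is finite over $O$ with residue field $\kappa$, so $\ord_{R/\mathfrak p}=v\circ N_{K(Q)/K}$. The prime $(\varpi)$ defines the Gauss valuation $w_0$, with residue field $\kappa(s)$. Hence \eqref{eq reciprocity} gives
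\[
\phi(\operatorname{div}g)=\ord_{s=0}(\partial_{w_0}\zeta)\bmod2.
\]

\smallskip
\emph{Step 3. The integer $\ord_{s=0}(\partial_{w_0}\zeta)$ is even.}

Let $w$ be a valuation of $F$ above $w_0$, with residue field $\kappa(w)$. By (b), $w(\lambda-1)>0$. If $w(x-1)>0$, then $\partial_w\{x,g\}=1$. Otherwise $x\neq1,\lambda$, and
\[
x=-\frac{f}{(x-1)^2}\cdot\Bigl(1+\frac{1-\lambda}{x-1}\Bigr)^{-1}.
\]
The last factor is a unit with residue $1$, and $f/(x-1)^2$ is a norm by \eqref{eq norm}. In both cases, \eqref{eq tame} shows that $\partial_w\{x,g\}$ is, up to sign, a norm from $\kappa'\otimes_\kappa\kappa(w)$. Consequently
\[
\partial_{w_0}\zeta=\prod_{w\mid w_0}N_{\kappa(w)/\kappa(s)}\bigl(\partial_w\{x,g\}\bigr)
\]
is, up to sign, a norm from $\kappa'(s)$. Such a function has even order at $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm threefolds}]
By Proposition \ref{prop motive}, it remains to prove that $M\neq0$. By (d), we have $v(\lambda(0))\geq2$. So the point $(s,x)=(0,\varpi)$ lies outside $B_K$, and
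\[
f(0,\varpi)=\varpi^2(1-\varpi)\bigl(1-\lambda(0)/\varpi\bigr).
\]
This is a norm, because principal units are norms in an unramified extension of complete fields. As $q_t(0)$ is also a norm, there is a point $P_1\in X(K)$ above $(0,\varpi)$. It satisfies $\phi(P_1)=1$.

Let $P_0$ be a rational point of the curve $\widetilde C_i$ lying over $\{x=0\}$. Then $\phi(P_0)=0$. By Proposition \ref{prop phi}, the cycle $P_1-P_0$ is a nonzero class of degree zero in $\CH_0(X_K)$.

If $M$ were zero, we would have $\CH_0(X_K)\simeq\Hom(\mathbf 1,(M_0)_K)=\Z$, and the degree map would be injective. Hence $M\neq0$.
\end{proof}

\begin{remark}
Take $k=\Q$, $K=\Q_2$ and $t=2$, and let $\theta$ be a primitive cube root of unity. The identity
\[
(2s+13)(s^2+4s+16)-63(s^2+2s+4)=2(s-22)(s^2+s+1)
\]
shows that $l=(2s+13)/63$. The required inequalities hold, and we obtain the example \eqref{eq example}.
\end{remark}

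\begin{remark}
The projector $\rho$ onto $M$ satisfies $2\rho=0$. It is not divisible by $2$, since $\rho=2\beta$ would give $\rho=\rho^2=2\rho\beta=0$. So Rost nilpotence fails for $X$ with $\F_2$-coefficients as well. By Theorem \ref{thm etale}, the class $\rho=\rho^7$ lies in the kernel of $\CH^3(X\times X)\to\HL^6(X\times X,\Z(3))$. In characteristic $0$, it follows from \cite[Lemma 4.3]{RS} that $\rho$ acts non-nilpotently on the unramified cohomology group $H^4_{\rm nr}(X\times X,\Q/\Z(3))$.
\end{remark}

\begin{remark}
The construction is $2$-primary and needs a valuation on $k$. It does not decide whether Rost nilpotence holds for threefolds after inverting $2$, or for threefolds over finite fields or over $\mathbb R$.
\end{remark}

\end{document}
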